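# The minimax rate of empirical vector quantization and k-means

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimax excess distortion of a $k$-point quantizer designed from $n$ samples of an arbitrary distribution on the unit ball of $\mathbb R^d$. For every fixed $d$ and all $n\ge k\ge3$, we show that it has exact order $\sqrt{k^{1-4/d}/n}$. This closes the gap left by Bartlett, Linder and Lugosi in 1998. The proof rests on a distribution-free, out-of-sample form of the distortion mismatch property of optimal quantizers. We also determine the dependence on $d$ up to a factor $\sqrt{\log\min(d,\log k)}$. In particular, the rate of $k$-means in high dimension is not $\sqrt{k/n}$: it is at least of order $\sqrt{k\log k/(n\log\log k)}$.

## 1. Introduction

Let $B$ be the closed unit ball of $\mathbb R^d$. For a nonempty finite set $A$ (a *codebook*) and a probability measure $P$ on $B$, put
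$$\rho_A(x)=\operatorname{dist}(x,A),\qquad D(P,A)=\int\rho_A^2\,dP,\qquad D_k(P)=\min_{|A|\le k}D(P,A).$$
The *minimax distortion redundancy* is
$$M(n,k,d)=\inf_{A_n}\ \sup_P\ \mathbb E\,[D(P,A_n)-D_k(P)],$$
where $A_n$ is a codebook of at most $k$ points computed from $n$ independent samples $X_1,\dots,X_n$ of $P$. An *empirically optimal* codebook is a measurable choice of a set $\hat A\subset B$ attaining $D_k(P_n)$, where $P_n$ is the empirical measure. Throughout, $c$ and $C$ denote positive absolute constants.

### Previous results

Bartlett, Linder and Lugosi [5] proved, for $k\ge3$ and $n$ large enough, that
$$c\sqrt{\frac{k^{1-4/d}}n}\ \le\ M(n,k,d)\ \le\ C\sqrt{\frac{d\,k^{1-2/d}\log n}{n}}.$$
They worked in the ball of radius $\sqrt d$, which multiplies $M$ by $d$. They conjectured that $dM$ has order $d^a\sqrt{k^{1-b/d}/n}$ for some $a\in[1,3/2]$ and $b\in[2,4]$. Antos [2] improved the constant in the lower bound. The bound $M\le C\sqrt{kd/n}$ is in [15].

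Dimension-free upper bounds began with the bound $Ck/\sqrt n$ of Biau, Devroye and Lugosi [6]. Bounds of order $\sqrt{k/n}$ times logarithms followed [11, 14, 7], including $C\log(n/k)\sqrt{k\log k/n}$ by Appert and Catoni [3]. The best is due to Cohen-Addad, Lattanzi and Schwiegelshohn [8]:
$$M(n,k,d)\le C\sqrt{k\log k/n}\qquad(k\ge2).\tag{1}$$

To my knowledge, the order of the lower bound of [5] has never been improved. Two gaps thus remained: a factor polynomial in $k$ in fixed dimension, and a factor $\sqrt{\log k}$ in high dimension.

### New results

**Theorem 1.** For all $n,k,d\ge1$,
$$M(n,k,d)\le C\,k^{-2/d}\min\Big\{1,\sqrt{kd/n}\Big\}.$$
If $d\ge2$ and $n\ge k$, every empirically optimal codebook has expected excess distortion at most $Ck^{-2/d}\sqrt{kd/n}$.

**Theorem 2.** Let $k\ge3$, $n,d\ge1$ and $L=\min\{d,\log k\}$. Then
$$M(n,k,d)\ge c\,k^{-2/d}\min\Big\{1,\sqrt{\frac{kL}{n\log(eL)}}\Big\}.$$

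These theorems have three consequences.

1. **Fixed dimension.** For $n\ge k\ge3$, we have $M\asymp_d\sqrt{k^{1-4/d}/n}$, with no logarithmic loss. Thus $b=4$.

2. **The power of $d$.** For $k\ge e^d$ and $n\ge kd$,
$$\frac{c\,d^{3/2}}{\sqrt{\log(ed)}}\sqrt{\frac{k^{1-4/d}}n}\ \le\ dM\ \le\ C\,d^{3/2}\sqrt{\frac{k^{1-4/d}}n}.$$
Thus $a=3/2$ in this range. No single $a$ works for all $k$ and $d$, since by [6] the case $k=3$, $d\to\infty$ forces $a=1$.

3. **High dimension.** For $d\ge\log k$ and $n\ge k\log k$,
$$M\ge c\sqrt{\frac{k\log k}{n\,(1+\log\log k)}}.$$
So no algorithm attains the rate $\sqrt{k/n}$, and (1) is optimal up to a factor $\sqrt{\log\log k}$.

Together with (1), the theorems show that, for all $k\ge3$, $n$ and $d$, the quantity $M$ equals $k^{-2/d}\min\{1,\sqrt{kL/n}\}$ up to a factor $C\sqrt{\log(eL)}$. I do not know whether this last factor can be removed. The proofs below do not use (1).

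### Method

Pagès and Sagna [16], extending Graf, Luschgy and Pagès [13], proved the *distortion mismatch* property: under a moment condition, $L^2$-optimal quantizers of a fixed nonsingular law remain rate-optimal in $L^s$ for $s<d+2$. Their proof compares the gain from inserting one point with the increment $D_k-D_{k+1}$ (the "micro-macro" inequality), and averages over the inserted point.

We apply this comparison to $P_n$ and transfer the result to $P$. This controls the loss of $\hat A$ at every scale, which is what a chaining argument needs.

For the lower bound we construct a distribution with very many exactly optimal codebooks. Both parts use the Pythagorean identity: if a finite measure $\nu$ has centroid $\bar x$, then
$$\int|x-z|^2d\nu=\int|x-\bar x|^2d\nu+\nu(\mathbb R^d)\,|z-\bar x|^2.\tag{2}$$

## 2. A distribution-free mismatch inequality

We write $\mu f=\int f\,d\mu$, and $B(y,t)$ for a closed ball. By comparing volumes, for $0<s\le2$ an $s$-separated subset of $B$ has at most $(4/s)^d$ points. Hence $B$ has an $s$-net of at most that size. Set
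$$h=32k^{-1/d},\qquad \Delta=\frac{h^2}{8k}=128\,k^{-1-2/d}.$$

The first lemma is a uniform version of the two estimates used in [13, 16].

**Lemma 3.** Let $\mu$ be any probability measure on $B$.

(a) $D_k(\mu)-D_{k+1}(\mu)\le\Delta$.

(b) If $A$ attains $D_k(\mu)$ and $\rho_A(y)\ge t>0$, then $\mu(B(y,t/4))\le2\Delta/t^2$.

*Proof.* (a) Take an optimal partition into $k+1$ cells. If a cell is null, the difference is zero. Otherwise the codepoints are the centroids of the cells, and lie in $B$. More than $(k+1)/2$ cells have mass at most $2/(k+1)$. Two of their centroids are within distance $4(2/k)^{1/d}\le8k^{-1/d}$. Assign one of these two cells to the centroid of the other. By (2), the distortion increases by at most $(2/k)\cdot64k^{-2/d}=\Delta$.

(b) Adding $y$ to $A$ lowers the loss on $B(y,t/4)$ by at least $(3t/4)^2-(t/4)^2=t^2/2$. The total gain is at most $\Delta$ by (a). ∎

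Now let $n\ge k$, let $\hat A$ be empirically optimal, and put
$$T=h\sqrt{n/k}=\sqrt{8n\Delta},\qquad r=\min(\rho_{\hat A},T),\qquad Q=P+P_n.$$

**Lemma 4 (out-of-sample mismatch).** For all $t>0$,
$$\mathbb E\,Q(r>t)\le2(h/t)^{d+2}.$$
Consequently, for all $s>0$,
$$\mathbb E\,Q\big[r^2\mathbf 1_{\{r>s\}}\big]\le8h^2\min\{1,(h/s)^d\}.\tag{3}$$

*Proof.* We may assume $t<\min(2,T)$. Partition $B$ into at most $(32/t)^d=k(h/t)^d$ fixed cells of diameter at most $t/4$. By Lemma 3(b), a cell meeting $\{r>t\}$ has $P_n$-mass at most $u=2\Delta/t^2$.

If a cell has $P$-mass $p$, its sample count $Z$ is binomial, and
$$p\Pr(Z\le nu)\le p\,(nu+1)\,\mathbb E\frac1{Z+1}\le u+\frac1n.$$
Since $1/n=8\Delta/T^2\le8\Delta/t^2$, each cell contributes at most $2u+1/n\le12\Delta/t^2$. Summing over the cells proves the first claim.

For $s\ge h$, integrating this tail bounds the left side of (3) by $(2+4/d)h^2(h/s)^d$. For $s<h$, add the contribution of $\{r\le h\}$, which is at most $2h^2$, to the bound at $s=h$. ∎

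## 3. Proof of Theorem 1

A fixed net of $k$ points has distortion at most $16k^{-2/d}$. It therefore suffices to prove the bound $Ck^{-2/d}\sqrt{kd/n}$ for $n\ge k$. Since $\mathbb EP_nr^2\le\mathbb ED_k(P_n)\le D_k(P)$,
$$\mathbb E\,Pr^2-D_k(P)\le\mathbb E(P-P_n)r^2.\tag{4}$$

### 3.1 Dimension $d\ge2$

We use a standard self-normalized inequality (cf. [9]).

**Lemma 5.** Let $\mathcal G$ be a fixed finite class of bounded functions with $\log|\mathcal G|\le H$. For any $\hat g\in\mathcal G$ depending on the sample,
$$\mathbb E(P-P_n)\hat g\le2\sqrt{H\,\mathbb EQ\hat g^2/n}.$$

*Proof.* Let $(X_i')$ be an independent copy of the sample, and let $\zeta_i(g)=g(X_i')-g(X_i)$. These variables are symmetric, so $\mathbb E\exp(\lambda\zeta_i-\lambda^2\zeta_i^2/2)\le1$. By Jensen's inequality,
$$\mathbb E\max_{g\in\mathcal G}\sum_i\big(\lambda\zeta_i(g)-\lambda^2\zeta_i(g)^2/2\big)\le H.$$
Taking $g=\hat g$ gives $\lambda n\,\mathbb E(P-P_n)\hat g\le H+\lambda^2n\,\mathbb EQ\hat g^2$. Now optimize over $\lambda>0$. ∎

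**Chaining.** For $i\in\mathbb Z$ let $s_i=2^ih$. If $s_i<2$, fix an $s_i$-net of $B$ with at most $(4/s_i)^d\le k2^{-id}$ points. Move each point of $\hat A$ to a nearest net point, call the resulting set $A_i$, and define
$$\psi_i=\big(\min(\rho_{A_i},T)-2s_i\big)_+.$$
If $s_i\ge2$, set $\psi_i=0$. In both cases $(r-3s_i)_+\le\psi_i\le(r-s_i)_+$ on $B$. Hence, with uniform convergence on $B$,
$$r^2=\sum_{i:\,s_i<2}g_i,\qquad g_i=\psi_i^2-\psi_{i+1}^2,\qquad |g_i|\le12s_i\,r\,\mathbf 1_{\{r>s_i\}}.$$

The function $g_i$ is determined by at most two sets. Each has at most $k$ elements and lies in a fixed net of size at most $k2^{-id}$. So $g_i$ belongs to a fixed class whose log-cardinality is at most $2k2^{-id}$ if $i\ge0$, and at most $2k(1+|i|d)$ if $i<0$. Lemma 5 and (3) give
$$\mathbb E(P-P_n)r^2\le Ch^2\sqrt{\frac kn}\Big(\sum_{i\ge0}2^{i(1-d)}+\sum_{i<0}2^i\sqrt{1+|i|d}\Big)\le Ch^2\sqrt{\frac{kd}n}.\tag{5}$$

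**Removing the truncation.** Lemma 3(b) with $y=X_i$ gives $\rho_{\hat A}(X_i)\le\sqrt{2n\Delta}=T/2$. Let $R(x)$ be the distance from $x$ to the sample. If $\rho_{\hat A}(x)>T$, then $R(x)>T/2$ and $\rho_{\hat A}(x)\le2R(x)$.

Given $n+1$ points of $B$, draw around each an open ball of half its nearest-neighbour distance. These balls are disjoint and lie in $2B$. By exchangeability, $\mathbb E\,PR^d\le4^d/(n+1)$. Since $T\ge h$ and $d\ge2$,
$$\mathbb E\,P(\rho_{\hat A}^2-r^2)\le4(h/2)^{2-d}\,\frac{4^d}n\le\frac{h^2k}n\le h^2\sqrt{\frac kn}.$$
With (4) and (5), this proves Theorem 1 for $d\ge2$.

### 3.2 Dimension one

Here the first series in (5) diverges. Instead we average over the inserted point, as in [16]. We claim that
$$\mathbb E(P-P_n)r^2\le C\sqrt{\Delta/n}.\tag{6}$$

For an interval $J$, let $Z(J)$ be the supremum of $|(P-P_n)(I)|$ over intervals $I\subset J$. For fixed $J$, symmetrization and Doob's inequality along the ordered sample give $\mathbb EZ(J)^2\le CP(J)/n$.

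Write
$$r(x)^2=\frac92\int f_y(x)\,dy,\qquad f_y(x)=r(x)\mathbf 1_{\{9|x-y|<r(x)\}}.$$
For $x\in B$, only $|y|\le2$ contributes. Since $r$ is 1-Lipschitz, the set $\{x:9|x-y|<r(x)\}$ is an interval inside $B(y,r(y)/8)$, and $f_y$ has total variation at most $3r(y)$. Integration by parts gives
$$(P-P_n)r^2\le14\int_{-2}^2r(y)\,Z\big(B(y,r(y)/8)\big)\,dy.$$

Fix $y$. For $t\in\{T,T/2,T/4,\dots\}$ put
$$J_t=B(y,t/8),\qquad p_t=P(J_t),\qquad E_t=\{t/2<r(y)\le t\}.$$
By Cauchy–Schwarz, the expected integrand is at most
$$C\sum_t t\sqrt{p_t\Pr(E_t)/n}.$$
We split this sum in two.

- Consider the scales with $p_t\le16\Delta/t^2$. If there are any, let $t_*$ be the largest. As $p_t$ increases with $t$, they contribute at most $Ct_*\sqrt{p_{t_*}/n}\le C\sqrt{\Delta/n}$.
- At every other scale, Lemma 3(b) shows that $E_t$ implies $P_n(J_t)\le8\Delta/t^2<p_t/2$. By Chebyshev's inequality, $\Pr(E_t)\le4/(np_t)$. These scales contribute at most $CT/n\le C\sqrt{\Delta/n}$.

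This proves (6).

Now let $j=\lfloor k^{3/2}/(2\sqrt n)\rfloor\le k/2$. Let $A_n$ consist of an empirically optimal $(k-j)$-point codebook and the midpoints of $j$ equal subintervals of $[-1,1]$.

Define $T$ and $r$ with $k-j$ in place of $k$. Then $T>16/(j+1)$, so $T>2$ if $j=0$ and $T>1/j$ otherwise. In either case $\rho_{A_n}\le r$ on $B$. By (4), (6) and Lemma 3(a),
$$\mathbb ED(P,A_n)-D_k(P)\le Ck^{-3/2}n^{-1/2}+Cjk^{-3}\le Ck^{-3/2}n^{-1/2}.$$
This completes the proof of Theorem 1. ∎

*Remark.* Plain empirical optimization is not minimax when $d=1$. Put mass $1/n$ at the point $1$, and spread the rest uniformly over a tiny interval near $0$. For $n\ge k\ge2$, empirical optimization then has expected excess distortion at least $c/n$. This exceeds the minimax rate when $n\ll k^3$.

## 4. From tied codebooks to lower bounds

A **gadget** with parameters $(\kappa,m,\gamma)$, where $0<\gamma\le1$, consists of:

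- a finite set $Y$ in the ball $B(0,3)$ of some $\mathbb R^{d_0}$;
- weights $\omega(y)>0$ and levels $\lambda(y)\in[0,4]$;
- a number $\beta>0$;
- a subset $Y_0\subset Y$ of $m$ points, each of weight one.

We require three properties.

**(G1)** $\omega(Y)\le2m$ and $\kappa\beta\le2m$.

**(G2)** For every $z$, $\ \sum_{y\in Y}\omega(y)\big(\lambda(y)-|y-z|^2\big)_+\le\beta$.

**(G3)** For each $\sigma\in\{\pm1\}^{Y_0}$ there is a map $\pi_\sigma:Y\to\mathbb R^{d_0}$ with at most $\kappa$ values such that
$$\sum_{y\in Y}\omega(y)|y-\pi_\sigma y|^2=\sum_{y\in Y}\omega(y)\lambda(y)-\kappa\beta.$$
Moreover, for uniformly random $\sigma$,
$$\mathbb E\sum_{y\in Y_0}\sigma(y)|y-\pi_\sigma y|^2\le-\gamma m.$$

Property (G2) is a dual certificate that all the quantizers $\pi_\sigma$ are exactly optimal. The following reduction uses the tiling and Assouad argument of [5].

**Proposition 6.** If such a gadget exists, then for $d\ge d_0$, $k>\kappa$ and all $n$,
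$$M(n,k,d)\ge c\gamma^2k^{-2/d}\min\Big\{1,\sqrt{\frac{km}{\kappa n}}\Big\}.$$

*Proof.* Take $g=\lfloor(k-1)/\kappa\rfloor\ge k/(2\kappa)$ copies of the gadget. Add $k-g\kappa\in[1,\kappa]$ single points of weight $\beta$ and level $1$. Centre these at most $k$ objects at 10-separated sites of $\mathbb R^d$. By comparing volumes, everything fits in a ball of radius $13k^{1/d}$. We work at this scale and divide distortions by $169k^{2/d}$ at the end.

Let $Y^*$ be the union of all these objects. Let $Y_0^*$ be the union of the copies of $Y_0$, of size $m^*=gm$. Property (G2) holds for $Y^*$, because any $z$ receives positive terms from at most one site. Combine the maps $\pi_\sigma$ of the copies, and map each single point to itself. Then (G3) holds with $k,m^*$ in place of $\kappa,m$.

Let $0<\varepsilon\le1/2$. Change the weight of each $y\in Y_0^*$ to $1+\varepsilon\sigma(y)$. Add weight $m^*-\varepsilon\sum_y\sigma(y)$ to one fixed single point. The total weight $W$ does not depend on $\sigma$, and $m^*\le W\le5m^*$ by (G1). Let $P_\sigma$ be the normalized measure.

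For $|A|\le k$ put $f_A=\min(\rho_A^2,\lambda)$. Summing (G2) over $z\in A$ gives $\sum\omega f_A\ge\sum\omega\lambda-k\beta$. Comparing $A$ with $\pi_\sigma$ therefore yields
$$W\big[D(P_\sigma,A)-D_k(P_\sigma)\big]\ge\varepsilon\sum_{y\in Y_0^*}\sigma(y)\big(f_A(y)-|y-\pi_\sigma y|^2\big).\tag{7}$$

Flipping one sign changes two masses, both at least $1/(2W)$, by $2\varepsilon/W$. The $\chi^2$-divergence between the two laws is thus at most $16\varepsilon^2/W$. By Pinsker's inequality, their $n$-fold products are within total variation distance $3\varepsilon\sqrt{n/m^*}$. Since $0\le f_A\le4$, any estimator $A_n$ satisfies, for uniform $\sigma$,
$$|\mathbb E\,\sigma(y)f_{A_n}(y)|\le6\varepsilon\sqrt{n/m^*}.$$

Choose $\varepsilon=(\gamma/12)\min\{1,\sqrt{m^*/n}\}$. By (7) and (G3), the average excess distortion is at least $\varepsilon\gamma m^*/(2W)\ge\varepsilon\gamma/10$. Rescaling completes the proof. ∎

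**The elementary gadget.** Take $Y=Y_0=\{-1,0,1\}$, $\lambda\equiv\beta=1/2$ and $\kappa=2$. Let $\pi_\sigma$ send $0$ and an endpoint of smallest sign to their midpoint, and fix the other endpoint. This is a gadget with $\gamma=1/24$. Hence, for $k\ge3$,
$$M(n,k,d)\ge ck^{-2/d}\min\{1,\sqrt{k/n}\},\tag{8}$$
which is the bound of [5]. To improve it we need gadgets with $m/\kappa$ large.

## 5. A gadget with many ties

**Proposition 7.** There are absolute constants $\gamma>0$ and $C_0\ge1$, and an infinite geometric progression of integers $q$ with ratio $16$, such that for each of these $q$ there is a gadget with parameter $\gamma$ and
$$m/\kappa\ge q/2,\qquad d_0\le C_0q\log q,\qquad\log\kappa<C_0q\log q.$$

The tied clusters will be "lines" of $q$ points, with exponentially many lines through each point. A random half of the points then still contains many disjoint lines. Eisenstat and Angluin [10] used a related phenomenon for the VC dimension of $k$-fold unions. Here we must also realize the lines as exactly optimal Euclidean clusters, with a constant margin.

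Fix the constants
$$\theta=10^{-4},\qquad\xi=\theta/4,\qquad\eta=\xi/4,\qquad\delta=\eta/8,\qquad\alpha=1+\eta.$$

### 5.1 A code

**Lemma 8.** There is an absolute constant $K\ge1/\eta+2$ with the following property. For $\ell=3840\cdot16^i$ with $i$ large, there is a linear code $\mathcal C\subset\mathbb F_2^\ell$ of minimum distance $w=\ell/4$ such that:

1. at least $2^{\ell/2000}$ codewords have weight exactly $w$;
2. no $K$ distinct codewords have all pairwise distances at most $(1+\xi)w$.

*Proof.* **Step 1: many words of minimum weight.** This step is the construction of Ashikhmin, Barg and Vlăduţ [4]. The Garcia–Stichtenoth tower [12] gives curves over $\mathbb F_{256}$ of genus $g\le16^i$ with at least $R=15\cdot16^i$ rational points. Fix $R$ such points. By Weil's bound, the number of divisor classes of a given degree is at most $17^{2g}\le2^{0.55R}$.

For large $R$, one class therefore contains at least $2^{R/3}$ of the $\binom R{R/2}$ sums of $R/2$ distinct chosen points. Take a divisor $G$ in this class whose support avoids the chosen points, and evaluate the Riemann–Roch space $\mathcal L(G)$ at those points. A nonzero function has at most $R/2$ zeros among them, and at least $2^{R/3}$ functions have exactly $R/2$.

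Encode each symbol by the binary Hadamard code of length $256$, whose nonzero words have weight $128$. This gives a binary linear code $\mathcal C_1$ of length $\ell=256R$ and minimum distance $w=\ell/4$. It has at least $2^{\ell/768}$ words of weight $w$.

**Step 2: a Plotkin-type bound.** View words as $0/1$ vectors in $\mathbb R^\ell$. The total variance of the uniform law on any $s$ codewords is at least $(w/2)(1-1/s)$.

Suppose that $S\subset\mathcal C_1$ lies in a Euclidean ball of squared radius $(1+\theta)w/2$. Condition a uniform element of $S$ on its $\lceil\theta\ell\rceil$ coordinates of largest variance. The expected conditional total variance is at most $(1-\theta)(1+\theta)w/2$. There are at most $2^{\lceil\theta\ell\rceil}$ conditioning classes, so it is also at least $(w/2)(1-2^{\lceil\theta\ell\rceil}/|S|)$. Thus, for large $\ell$,
$$|S|\le\theta^{-2}2^{\lceil\theta\ell\rceil}\le2^{2\theta\ell}.$$

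**Step 3: a random subcode,** in the manner of [17]. Let $t_0=2/\theta$ and $t=(t_0+1)/\theta$. Call a $t$-tuple of distinct codewords *close* if its pairwise distances are at most $(1+\xi)w$. By (2), the squared distance from any later word of a close tuple to the centroid of the first $t_0$ words is at most
$$(1+\xi)w-(w/2)(1-1/t_0)=(1+\theta)w/2.$$
By Step 2, there are at most $2^{\ell(t_0+2\theta t)}$ close tuples.

Let $\mathcal C$ be the kernel of a uniformly random linear map $\mathcal C_1\to\mathbb F_2^{\lceil3\theta\ell\rceil}$. The expected number of linearly independent close tuples in $\mathcal C$ is at most $2^{\ell(t_0-\theta t)}=2^{-\ell}$.

Distinct nonzero words survive pairwise independently, and the expected number of surviving words of weight $w$ is at least $2^{\ell/1000-1}$. By the inequalities of Markov and Chebyshev, some $\mathcal C$ satisfies property 1 and contains no independent close tuple. Any $K=2^t$ distinct vectors include $t$ independent ones, which gives property 2. ∎

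### 5.2 Lines are optimal clusters

Let $q=2^j$ be the largest power of two with $q\le\ell/10^4$. From now on $q$ exceeds a sufficiently large absolute constant. The number $N$ of codewords of weight $w$ satisfies $N\ge32^q$.

Put $F=\mathbb F_2^j$. Let $\mathcal X$ be the space of $j\times\ell$ binary matrices whose rows lie in $\mathcal C$. Write $x_1,\dots,x_\ell\in F$ for the columns of $x$, and $\|x\|$ for the number of nonzero columns. Then
$$x\ne0\ \Rightarrow\ \|x\|\ge w,\qquad\operatorname{rank}x\ge2\ \Rightarrow\ \|x\|\ge3w/2.\tag{9}$$
Indeed, the union of the supports of two independent rows $u,v$ has size $\frac12(\operatorname{wt}u+\operatorname{wt}v+\operatorname{wt}(u+v))$.

A *line* is a set $\{x+a\otimes v:a\in F\}$ with $x\in\mathcal X$ and $v\in\mathcal C\setminus\{0\}$. It is *short* if $v$ has weight $w$. Every line has $q$ points. Every point lies on $N$ short lines, and two distinct points lie on at most one line.

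Choose unit vectors $\phi(a)$, $a\in F$, in dimension at most $Cj$, with $|\langle\phi(a),\phi(a')\rangle|\le\delta$ for $a\ne a'$. Normalized random sign vectors suffice, by Hoeffding's inequality. Define
$$\Phi(x)=w^{-1/2}\big(\phi(x_1),\dots,\phi(x_\ell)\big).$$
Then $|\Phi(x)|=2$ and
$$|\Phi(x)-\Phi(x')|^2\ge2(1-\delta)\|x-x'\|/w.\tag{10}$$

For a finite Euclidean set $S$, let $\operatorname{cost}(S)$ be the sum of squared distances to its centroid, and let $\operatorname{gain}(S)=\alpha|S|-\operatorname{cost}(S)$. Both are zero for the empty set. By (2), for finite sets $S$ and $E$,
$$|S|\operatorname{gain}(S)=\sum_{y,y'\in S}\Big(\alpha-\frac{|y-y'|^2}2\Big),\tag{11}$$
$$\sup_z\sum_{y\in E}(\alpha-|y-z|^2)_+=\max_{S\subset E}\operatorname{gain}(S).\tag{12}$$

We identify $\mathcal X$ with its image under $\Phi$. On a short line, exactly $w$ columns run through $F$ and the others are constant. So every short line has exactly the same cost, namely $c_*=\operatorname{cost}(\phi(F))$. This number lies between $(q-1)(1-\delta)$ and $(q-1)(1+\delta)$. The common gain of the short lines satisfies
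$$\beta:=\alpha q-c_*\in[\eta q/2,\ 2\eta q].$$

**Lemma 9.** Every $S\subset\mathcal X$ has $\operatorname{gain}(S)\le\beta$.

*Proof.* By (12), it suffices to treat $S=\{x:|\Phi(x)-z|^2<\alpha\}$ for arbitrary $z$. If a nonempty subset $S'\subset S$ has centroid $z'$ and variance $V=\operatorname{cost}(S')/|S'|$, then
$$V+|z-z'|^2\le\alpha.\tag{13}$$

Call two points $x,x'$ *far* if $\|x-x'\|>(1+\xi)w$. By (10), a set of $1/\eta$ pairwise far points has variance at least $(1-\delta)(1+\xi)(1-\eta)>\alpha$. So $S$ contains no such set. By Ramsey's theorem there is an absolute constant $K_1$ such that either $|S|\le K_1$, or $S$ contains a set $S_0$ of $K$ points, no two of which are far. In the first case, $\operatorname{gain}(S)\le\alpha K_1\le\beta$ because $q$ is large. Assume the second case.

*The set $S_0$ lies on a line.* By (9), all its nonzero differences have rank one. Fix $x_0\in S_0$ and write the other points as $x_0+a\otimes v$. For nonzero factors, $a\otimes v+a'\otimes v'$ has rank two unless $a=a'$ or $v=v'$. So any two of the pairs $(a,v)$ share a coordinate. It follows that they all have the same $a$ or all have the same $v$. In the first case, their vectors $v$, together with $0$, contradict property 2 of Lemma 8. Hence $S_0$ lies on a line, of direction $v$ say.

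*All of $S$ lies on this line.* Suppose that $y\in S$ does not. Then at most two points of the line differ from $y$ by a rank-one matrix. To see this, let $y-x=a\otimes u$ and $y-x'=a'\otimes u'$ for distinct points $x,x'$ of the line. We have $u,u'\ne v$, while $a\otimes u+a'\otimes u'$ has rank one with row vector $v$. This forces $a=a'$ and $x'=x+a\otimes v$, so $x$ determines $x'$.

Remove these at most two points from $S_0$ to obtain a set $S'$ with $|S'|\ge1/\eta$. Its variance is at least $(1-\delta)(1-\eta)\ge1-2\eta$. By (13), its centroid $z'$ satisfies $|z-z'|^2\le3\eta$. On the other hand, (2), (9) and (10) give
$$|\Phi(y)-z'|^2\ge3(1-\delta)-\alpha\ge2-2\eta.$$
Hence $|\Phi(y)-z|\ge\sqrt{2-2\eta}-\sqrt{3\eta}>\sqrt\alpha$, a contradiction.

*Subsets of lines have gain at most $\beta$.* Adding a new point of $\phi(F)$ to a subset of size $s\ge1$ increases the cost by at most
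$$\frac s{s+1}\Big(1+\frac1s+3\delta\Big)\le\alpha.$$
So every $|S|$-point subset of $\phi(F)$ has cost at least $c_*-\alpha(q-|S|)$. Apply this in $w$ of the columns in the support of $v$. We get $\operatorname{cost}(S)\ge c_*-\alpha(q-|S|)$, that is, $\operatorname{gain}(S)\le\beta$. ∎

### 5.3 Disjoint lines in a random set

The next proof is a continuous-time version of the Rödl nibble with equalized deletion probabilities (cf. [1]).

**Lemma 10.** Let $q$ be large. Consider a $q$-uniform hypergraph on $m$ vertices in which every vertex lies in exactly $N\ge32^q$ edges, and two vertices lie in at most one edge. With probability at least $1/20$, a uniformly random vertex set $U_0$ contains at least $m/(20q)$ disjoint edges.

*Proof.* For $0\le t\le1$ put $u=u(t)=e^{-2t}/2$ and $\Lambda=\Lambda(t)=Nu^{q-1}$. Note that $\Lambda\ge2^q$. We define a decreasing Markov process $U_t$ started at $U_0$.

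An edge is *live* if it lies in $U_t$. A live edge is *eligible* if each of its vertices lies in at most $2\Lambda$ live edges. Each eligible edge is selected at rate $1/\Lambda$, and its vertices are then deleted. In addition, each $y\in U_t$ is deleted alone at rate
$$2-\Lambda^{-1}\,\#\{\text{eligible edges through }y\}.$$
This rate is nonnegative, and every remaining vertex has total deletion rate exactly $2$. The selected edges are disjoint and lie in $U_0$.

A pair of vertices lies in at most one edge. So a set $S\subset U_t$ loses a vertex at a rate between $2|S|-|S|^2/\Lambda$ and $2|S|$. Integrating, for every fixed $S$ with $|S|\le3q$,
$$u^{|S|}\le\Pr(S\subset U_t)\le(1+\tau)u^{|S|},\qquad\tau=\exp(9q^22^{-q})-1.\tag{14}$$

Condition on a given edge $e$ being live, and fix $y\in e$. Let $Z$ count the other live edges through $y$, and put $\mu=(N-1)u^{q-1}\le\Lambda$. Edges through $y$ meet only at $y$, so (14) gives
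$$\mathbb EZ=(1+O(\tau))\mu,\qquad\mathbb EZ(Z-1)\le(1+\tau)\mu^2.$$
Thus $\mathbb E(Z-\mu)^2\le C(\tau\mu^2+\mu)$, and $\Pr(Z+1>2\Lambda)\le Cq^22^{-q}$. By a union bound over $y\in e$, a live edge is eligible with conditional probability at least $1/2$.

The expected number of selected edges is therefore at least
$$\int_0^1\frac{mN}q\cdot\frac{u^q}{2\Lambda}\,dt=\frac m{2q}\int_0^1u\,dt\ge\frac m{10q}.$$
This number of edges never exceeds $m/q$, and the lemma follows. ∎

### 5.4 Proof of Proposition 7

Add $q+1$ orthonormal directions $e_0,\dots,e_q$. Above each $x\in\mathcal X$ place:

- $q$ *light* points $y_{x,i}=(\Phi(x),\sqrt\alpha\,e_i)$, $1\le i\le q$, each of weight $1$ and level $\alpha$;
- one *heavy* point $o_x=(\Phi(x),\sqrt{\alpha/q}\,e_0)$, of weight $q$ and level $\beta/q$.

Let $Y$ be the set of all these points and $Y_0$ the set of light points. For fixed $i$, the points $y_{x,i}$ form a *layer*, which is an isometric copy of $\mathcal X$. Put
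$$m=q|\mathcal X|,\qquad b=|\mathcal X|/32,\qquad\kappa=|\mathcal X|+b.$$
Here $b$ is an integer, because $|\mathcal X|$ is a large power of two.

All points have norm at most $3$, property (G1) holds, and $m/\kappa\ge q/2$. The dimension is at most $Cj\ell+q+1$, and $\kappa<2^{j\ell+1}$. Since $\ell\le Cq$, these are the required bounds. Multiplying $\ell$ by $16$ multiplies $q$ by $16$. It remains to check (G2) and (G3).

**Clusters above one point.** Consider the cluster formed by $o_x$ and $s$ light points above $x$. The vectors $u_i=y_{x,i}-o_x$ satisfy $\langle u_i,u_{i'}\rangle=\alpha\mathbf 1_{\{i=i'\}}+\alpha/q$. The weighted cost of the cluster is therefore exactly
$$\sum_i|u_i|^2-\frac{|\sum_iu_i|^2}{q+s}=s\alpha.\tag{15}$$
The same inner products show that each of its light points has squared distance $\alpha-\alpha/(q+s)$ from the weighted centroid.

**Proof of (G2).** Suppose first that no heavy point contributes a positive term at $z$. Points in different layers have squared distance at least $2\alpha$. If $S\subset Y_0$ has parts $S_i$ in the layers, then (11) and Lemma 9 give
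$$|S|\operatorname{gain}(S)\le\sum_i|S_i|\operatorname{gain}(S_i)\le|S|\beta.$$
So (G2) at $z$ follows from (12).

Suppose next that $o_x$ contributes. Then $|z-o_x|^2<\beta/q\le2\eta$. Every other heavy point has squared distance at least $2(1-\delta)$ from $o_x$. Every light point not above $x$ has squared distance at least $2(1-\delta)+\alpha\ge3$ from $o_x$. By the triangle inequality, none of these points contributes. If $s$ light points above $x$ contribute, then by (15) the sum in (G2) is at most $\beta+s\alpha-s\alpha=\beta$.

**Proof of (G3).** Choose any $b$ disjoint short lines in the layers, and make each a cluster. Assign every remaining light point to the cluster of its heavy point. Let $\pi$ send each of these $\kappa$ clusters to its weighted centroid. By (15), the total cost is
$$bc_*+\alpha(m-bq)=\alpha m-b\beta=\sum_y\omega(y)\lambda(y)-\kappa\beta.$$
This is the identity in (G3), whichever lines were chosen.

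Each $\phi(a)$ has squared distance at most $1+3\delta$ from the centroid of $\phi(F)$. Hence each of the $m/32$ points on the chosen lines satisfies
$$|y-\pi y|^2\le1+3\delta\le\alpha-\eta/2.$$
For every other light point, $|y-\pi y|^2$ is within $2/q$ of $\alpha$.

Apply Lemma 10 to the short lines of all layers, with $U_0=\{\sigma=1\}$. With probability at least $1/20$, we can choose $b$ disjoint short lines on which all signs are positive. Use them to define $\pi_\sigma$. On this event,
$$\sum_{y\in Y_0}\sigma(y)\big(|y-\pi_\sigma y|^2-\alpha\big)\le-\frac{\eta m}{64}+\frac{2m}q.$$
Off this event, use a fixed family of $b$ parallel short lines. The coefficients $|y-\pi y|^2-\alpha$ are then deterministic and bounded by $2$ in absolute value, so this case contributes at most $2\sqrt m$ to the expectation. Since $\mathbb E\sum_y\sigma(y)=0$,
$$\mathbb E\sum_{y\in Y_0}\sigma(y)|y-\pi_\sigma y|^2\le-\frac{\eta m}{1280}+\frac{2m}q+2\sqrt m\le-\frac{\eta m}{2000}$$
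for large $q$. Thus (G3) holds with $\gamma=\eta/2000$. ∎

## 6. Proof of Theorem 2

If $L$ is below a sufficiently large absolute constant, the theorem follows from (8).

Otherwise, take the largest $q$ in Proposition 7 with $q\le L/(C_0\log L)$. Then $q\ge L/(16C_0\log L)$ and $C_0q\log q\le L$. The corresponding gadget satisfies $d_0\le d$ and $\kappa<k$, and has $m/\kappa\ge cL/\log L$. Proposition 6 now gives the stated bound. ∎
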